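# Poissonian statistics and an anomalous Bramson correction in the genealogy of planar coalescing random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start a random walk from every site of $\mathbb Z^2$ and let walks coalesce when they meet. Each particle then carries a binary tree that records its mergers. We determine the extremes of this tree at large times. As in branching Brownian motion, the deepest leaves form a randomly shifted, decorated Poisson process. Their depth, however, does not follow Bramson's formula. The interaction replaces the universal coefficient $3/2$ by $3/2+(\alpha-1)(\alpha-2)/2=5.326\ldots$, where $\alpha=4.311\ldots$ is Devroye's constant. To find this number we show that a certain logarithmic generating function is asymptotically quadratic, and we read off its two coefficients from two exact identities.

## 1. Introduction

Coalescing random walks are among the basic interacting particle systems. They describe diffusion-limited aggregation of clusters and, by duality, the genealogies of the voter and stepping stone models. At time $0$ every site of $\mathbb Z^2$ holds a particle. Particles perform independent simple random walks of rate one, and two particles that meet merge into one. Bramson and Griffeath [11] proved that the density of particles satisfies
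$$\varrho(t)\sim\frac{\log t}{\pi t}.\tag{1.1}$$
A particle carries a binary tree whose leaves are the initial sites it has collected. The *depth* $d(x)$ of a leaf $x$ is the number of mergers in which the walk from $x$ has taken part. The *height* of the tree is $H=\max_x d(x)$. We write $\mathbb P_t$ for the law of the tree at the origin at time $t$, given that the origin is occupied.

If merging partners were chosen uniformly at random, this tree would be a Yule tree of age $s=\log(1/\varrho(t))$; see [6]. The depths $d_u$ in a Yule tree form a branching random walk. Let $\alpha=4.311\ldots$ be the root larger than $2$ of $\alpha\log(2e/\alpha)=1$, and put
$$\lambda=\alpha/2,\qquad\text{so that}\qquad\alpha\log\lambda=\alpha-1 .$$
The height of the Yule tree is
$$\alpha s-\frac{3}{2\log\lambda}\log s+O(1).\tag{1.2}$$
This goes back to the work of Devroye, Reed and Drmota [15] on binary search trees; see also Corre [13]. The fluctuations are governed by the martingales
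$$W_s=\sum_u\lambda^{d_u-\alpha s},\qquad Z_s=\sum_u(\alpha s-d_u)\lambda^{d_u-\alpha s}.$$
We shall use that $Z_s$ converges almost surely to a limit $Z>0$ [8, 12], and that $\sqrt s\,W_s$ is tight [2].

Formula (1.2) is an instance of a picture first obtained for branching Brownian motion. There the maximum has Bramson's logarithmic correction with coefficient $3/2$ [10]. Its limit law is a Gumbel law shifted by the derivative martingale [18]. Arguin, Bovier and Kistler [3] showed that the leaders of the extremal clusters are Poissonian, and the full limit is a decorated Poisson process [1, 4]. The same picture holds for branching random walks [20] and for the planar Gaussian free field [9]. The coefficient is known to change when the model is made inhomogeneous in time [16]. It is natural to ask what happens in a homogeneous system when the independence of the branches is replaced by a true interaction.

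The plane is the critical case for this question. Any fixed number of lineages behaves as in the mean-field model [14]. The deepest leaves, however, are sensitive to all scales of time. Around time $e^i$ the deviation from mean-field behavior is of order $1/i$, and these deviations add up to the order of Bramson's correction. Logarithmic anomalies of this kind were predicted for persistence probabilities by renormalization group methods [17]. They were proved for the $k$-point densities by Lukins, Tribe and Zaboronski [19]. To our knowledge, the height of the tree has not been determined before.

We show that the Poissonian statistics survive the interaction and that the coefficient $3/2$ does not. Section 2 states the results, Section 3 contains the proofs, and Section 4 lists some open problems.

## 2. Main results

Set
$$m(t)=\alpha\log\frac1{\varrho(t)}-\frac{3+(\alpha-1)(\alpha-2)}{2\log\lambda}\,\log\log t .\tag{2.1}$$
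The second coefficient is $6.93\ldots$, against $1.95\ldots$ in (1.2).

**Theorem 1.** *There is a constant $C_*>0$ such that*
$$\lim_{t\to\infty}\ \sup_{k\in\mathbb Z}\Big|\mathbb P_t[H<k]-\mathbb E\exp\big(-C_*Z\lambda^{m(t)-k}\big)\Big|=0 .$$
*Moreover, there is a random sequence $(D(l))_{l\ge0}$ of nonnegative integers, with $D(0)\ge1$, for which the following holds. If $t\to\infty$ and $k-m(t)\to a$, then under $\mathbb P_t$*
$$\sum_x\delta_{d(x)-k}\ \Longrightarrow\ \sum_i\sum_{l\ge0}D_i(l)\,\delta_{h_i-l}.$$
*Given $Z$, the $h_i$ form a Poisson process on $\mathbb Z$ with mean $C_*Z\lambda^{-a-h}$ on $[h,\infty)$. The $D_i$ are independent copies of $D$, independent of the rest. The convergence is joint convergence in law of the numbers of points above finitely many levels.*

Thus the random shift is exactly the mean-field one, while the centering is not. The anomaly is already visible along a single lineage. Define $t_i$ by $\varrho(t_i)=e^{-i}$, so that $t_i\sim ie^i/\pi$. Let $N(t)$ be the number of mergers of the walk from the origin up to time $t$, and let
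$$u_i(z)=\mathbb E(1+z)^{N(t_i)} .$$

**Theorem 2.** *There is a continuous function $C(z)>0$ such that, uniformly in $z\in[0,3]$,*
$$u_i(z)\sim C(z)\,e^{2zi}\,i^{-z(2z+1)}\qquad(i\to\infty).$$

At fixed distinct sites, the $k$-point density is of order $\varrho^k(\log t)^{-\binom k2}$ [19]. Theorem 2 has the same form, with the negative real number $k=-2z$. The extremes select $z=\lambda-1$, and then $z(2z+1)=(\alpha-1)(\alpha-2)/2$.

The main ingredient is a local lemma, for which we need some notation. *Block $i$* is the interval $(t_i,t_{i+1}]$, and $N_i$ is the number of mergers of the tagged walk in it. The past up to time $t_i$ is $\mathcal F_i$. For a large integer $n$ and a small fixed $\varepsilon>0$, put
$$r=\lceil\log^2n\rceil,\qquad R=3r,\qquad\omega=n^\varepsilon .$$
A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event is *exceptional* if its probability is $O(e^{-An})$ for every $A$. Write $N(i,k)=N(t_k)-N(t_i)$. In an exponent of $1+z$, the symbol $\tilde N(i,k)$ stands for $\sum_{i\le l<k}(N_l\wedge r)$ if $z\ge0$, and for $N(i,k)$ if $z<0$.

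**Lemma 3.** *For $n/2\le i\le3n$ there are events $G_i\in\mathcal F_i$ and deterministic numbers $a_i=2+O(n^{-0.9})$ and $b_i=O(n^{-0.9})$ with the following properties.*

*(a) Outside an exceptional event, $\mathbb P[G_i^c\mid\mathcal F_{i-r-2}]\le e^{-\omega/5}$.*

*(b) On $G_i$, for $z\in\{-1,-\frac12\}\cup[0,3]$,*
$$\log\frac{\mathbb E[(1+z)^{\tilde N(i,i+R+1)}\mid\mathcal F_i]}{\mathbb E[(1+z)^{\tilde N(i,i+R)}\mid\mathcal F_i]}=a_iz+b_iz^2+O(n^{-1.4}).$$

*(c) On $G_i$, $\mathbb P[N_i=l\mid\mathcal F_i]=(1+O(n^{-1/3}))\,e^{-2}2^l/l!$ for $l\le r$, and $\mathbb P[N_i>r\mid\mathcal F_i]\le C^r/r!$.*

The point of (b) is that the error is summable and that no cubic term occurs. The cases $z=-1$ and $z=-\frac12$ can be solved exactly, so they determine all the others.

To treat the decorations at the same time, give the leaves i.i.d. marks $g(x)\in\{0,-1,\dots,-\infty\}$ with law $\nu$. From now on the height is $H=\max_x(g(x)+d(x))$. Let $v_n(k)=\mathbb P_{t_n}[H\ge k]$, and let $L=\lceil\log^{A_0}n\rceil$ for a large constant $A_0$.

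**Proposition 4.** *There are constants $C_\nu\ge0$, with $C_{\delta_0}>0$, such that the following holds uniformly in $\nu$. With $y=k-m(t_n)$,*
$$v_n(k)\le C(y_++L)\lambda^{-y}\ \text{ for all }k,\qquad v_n(k)=(C_\nu+o(1))\,y\lambda^{-y}\ \text{ for }L^2\le y\le n^{1/5}.$$

The passage from such a tail to the limit law follows the scheme of [18, 3]. The use of two absorbing barriers at a slowly growing distance from the front is borrowed from Nolen, Roquejoffre and Ryzhik [21].

## 3. Proofs

Constants $c,C$ may change from line to line. We choose $\varepsilon$ so small that each power $\omega^C$ below is at most $n^{0.01}$. Unless stated otherwise, block indices lie in $[n/4,4n]$. The heat kernel of the walk is $p_v$. We use the local limit theorem, including its moderate deviation form, without comment.

### 3.1. Preliminaries

Independent Poisson arrows define a *trajectory* from each space-time point. Let $X$ be a further, independent walk from the origin. A trajectory started at time $0$ is *absorbed* when it first meets $X$. Together with $X$, the unabsorbed trajectories form a system of coalescing walks, and $N(t)$ counts the absorption times in $(0,t]$.

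Let $\eta_j$ be the set of unabsorbed particles at time $t_j$. Let $\xi^j$ and $\bar\xi^j$ be the systems started at time $t_j$ from $\eta_j$ and from all sites, respectively, and evolved *without* absorption. Then $\xi^j\subset\bar\xi^j$, and $\bar\xi^j$ has density $\varrho(t-t_j)$.

The two exact identities are
$$\mathbb E\,2^{-N(t)}=\varrho(t),\qquad \mathbb P[N(t)=0]=-\varrho'(t)\sim\varrho(t)/t .\tag{3.1}$$
The first follows from translation invariance and Kraft's identity $\sum_x2^{-d(x)}=1$. For the second, let the starting time of the system recede. The set of leaves of the particle at the origin then evolves as a voter model. It becomes empty at rate one when it is a singleton, and cannot become empty in one step otherwise. So $-\varrho'$ is the density of trees with one leaf. It is monotone, and the asymptotics follow from (1.1) by the monotone density theorem.

Reimer's inequality [22] states that $\mathbb P[A\,\square\,B]\le\mathbb P[A]\,\mathbb P[B]$ for events that occur disjointly in a product space. It applies to the arrows by discretization, as in van den Berg and Kesten [7]; see also Arratia [5]. Distinct particles have disjoint ancestral trajectories, and a lower bound on a height is witnessed by such trajectories. This gives two facts.

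**(N1)** From any deterministic initial set, the occupation variables at a fixed time are negatively associated. In particular they obey Bernstein's inequality. For events of the form "$x$ is occupied by a particle of height at least $k$" at distinct sites, the probability of an intersection is at most the product.

**(N2)** Given $X$, the number of absorptions in an interval has $l$-th factorial moment at most the $l$-th power of its mean. If an event $B$ is witnessed by the particles absorbed at $l$ times, then $\{N(t)\ge k\}\cap B\subset\{N(t)\ge k-l\}\,\square\,B$. Hence, for $0\le z\le3$,
$$\mathbb E[(1+z)^{N(t)};B\mid X]\le4^l\,\mathbb P[B\mid X]\ \mathbb E[(1+z)^{N(t)}\mid X].$$

For a path $Y$ put
$$\Gamma_i(Y)=\inf_{t_i\le u\le t_{i+1}}\int_0^{\sqrt{t_i}}p_v(Y_{u+v}-Y_u)\,dv .$$

**Lemma 5.** *For every $A$ there is $c_A>0$ such that a random walk $Y$ satisfies $\mathbb P[\Gamma_i(Y)<c_Ai]\le C_Ae^{-Ai}$ for all $i$.*

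*Proof.* Fix an integer $u$ and consider the $k$ with $t_i^{1/4}\le4^k\le t_i^{1/2}$. Let $2^kD_k$ be the oscillation of $Y$ on $u+[4^{k-1},4^k]$, or on $u+[0,4^k]$ for the first $k$. The $D_k$ are independent and $\mathbb Ee^{D_k}\le C$. So $\sum D_k\le Ki$ except with probability $e^{-(K-C)i}$. In that case the oscillation on $u+[0,4^k]$ is at most $CK2^k$ for half of the $k$. Each such $k$ contributes at least $c(K)$ to the integral, for all starting times in $[u,u+1]$. Take a union bound over $u$. ∎

Call $Y$ *thick* in block $i$ if $\Gamma_i(Y)\ge i/\log i$. Failure to be thick is exceptional.

Fix a path $Y$ and an interval $I$ in block $i$. Consider trajectories whose expected number per site is at most $\varrho_*$ during $I+[0,\sqrt{t_i}]$. Each one that meets $Y$ then spends an expected time at least $\Gamma_i(Y)$ on it. Hence
$$\mathbb E\,\#\{\text{trajectories meeting }Y\text{ during }I\}\le\varrho_*\,(|I|+\sqrt{t_i})/\Gamma_i(Y).\tag{3.2}$$
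Heights do not decrease. So the same bound holds for the probability that $Y$ meets a particle of height at least $h$, if $\varrho_*$ bounds the density of such particles.

Let $\mu_i=\mathbb E[N_i\mid X]$. By (3.2), $\mu_i\le Ci/\Gamma_i(X)$. Also $\mu_i\le e^{-i}(J_i+t_{i+1})$, where $J_i$ counts the jumps of $X$ in the block. The minimum of these two bounds depends only on the increments of $X$ in blocks $i$ and $i+1$. By Lemma 5 with $A$ large, it has a bounded exponential moment of order $30$. Then (N2) and Cauchy–Schwarz give $\mathbb E\,16^{N(t_k)}\le e^{Ck}$.

Consequently, for $0\le z\le3$, $k\le4n$ and any exceptional event $B$,
$$\mathbb E[(1+z)^{N(t_k)};B]/u_k(z)\quad\text{and}\quad\mathbb E[(1+z)^{N(t_k)};N_i>r]/u_k(z)\quad\text{are negligible.}\tag{3.3}$$
The second claim uses (N2) and the bound $\mu_i\le C\log n$ for thick $X$.

### 3.2. Loss of memory

Cut each block into $2^p\in[e^\omega,2e^\omega)$ equal *steps*. Their endpoints are the *grid times*. Given $j$ and $(x,t)$, let $\mathcal A$ be the set of sites whose trajectories from time $t_j$ are at $x$ at time $t$. Let $V_j\in\mathcal F_j$ be the event that
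$$\mathbb P\big[\mathcal A\ne\emptyset,\ |\mathcal A\cap\eta_j|\le1\ \big|\ \mathcal F_j\big]\le e^{-r/3}\varrho(t)\tag{3.4}$$
for all grid times $t\in[t_{j+r},t_{j+6r}]$ and all $x$ with $|x-X(t_j)|\le t$. On $V_j$, the system $\xi^j$ has density $(1+O(e^{-r/3}))\varrho(t)$ at these points. Note that $e^{-r/3}$ is negligible.

**Lemma 6.** *The complement of $V_j$ is exceptional.*

*Proof.* The set $\eta=\eta_j\cup\{X(t_j)\}$ is negatively associated and has density $e^{-j}$. The left side of (3.4) is at most $4D$, where $D=\mathbb E[2^{-|\mathcal A\cap\eta|};\mathcal A\neq\emptyset\mid\eta]$. With $k=n^2$, Minkowski's inequality and (N1) give
$$\|D\|_k\le\mathbb E\big[(1-e^{-j}/2)^{|\mathcal A|/k};\mathcal A\ne\emptyset\big].$$
Sets with $|\mathcal A|>e^{j+r/2}$ contribute at most $\exp(-e^{r/2}/2k)$.

Now start the trajectories earlier by $u=t_{j+\lceil r/2\rceil+1}$. A set with $|\mathcal A|\le e^{j+r/2}$ then becomes empty with probability at least $1-|\mathcal A|\varrho(u)\ge\frac12$. Therefore, by (3.1),
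$$\mathbb P[1\le|\mathcal A|\le e^{j+r/2}]\le2\big(\varrho(t-t_j)-\varrho(t-t_j+u)\big)\le Ce^{-r/2}\varrho(t).$$
By Markov's inequality, (3.4) fails with probability at most $e^{-k}$. Outside an exceptional event, only $e^{O(n)}$ pairs $(x,t)$ are involved. ∎

### 3.3. Proof of Lemma 3 and Theorem 2

We work with $n/3\le i\le3n$. The idea is to condition on all arrows and on the positions of $X$ at the grid times. The absorptions then become almost independent rare events. Let $\mathcal G$ be the σ-field generated by these data and $\mathcal F_i$.

A site $y$ is *close* in the step $[u,u+s]$ if $|y-X(u)|\le\omega\sqrt s$. For close $y$, let $q_u(y)$ be the probability, given $\mathcal G$, that $X$ meets the trajectory from $(y,u)$ during the step. We cap this number at $\omega^2/n$, and set $q_u(y)=0$ for other sites.

The mean of $q_u(y)$ given the past at time $u$ is a deterministic function $h(y-X(u))$. The expected range of a planar walk gives $\|h\|_1\le Cs/n$. For a system $\xi$ and a block $k$ put
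$$\Lambda_k(\xi)=\sum_u\sum_{y\in\xi_u}q_u(y),\qquad\bar\Lambda_k=\sum_u\varrho(u)\|h\|_1\le C,$$
where $u$ runs over the steps of the block. We consider four properties of $\xi^i$ in the blocks $k\in[i,i+R]$.

- **(R1)** In each step at most one particle is close, it does not merge during the step, and the cap is not attained.
- **(R2)** The sum of the $q_u$ along any trajectory is at most $q:=\omega^C/n$.
- **(R3)** $|\Lambda_k-\bar\Lambda_k|\le\omega^Cn^{-1/2}$.
- **(R4)** Only close particles meet $X$.

The first three are $\mathcal G$-measurable.

**Step 1: (R1), (R2) and (R4).** We show that, given $\mathcal F_{i-r-2}$, these hold even for $\bar\xi^{\,i-r-2}$, except with probability $n^Ce^{-\omega}$. This system has density at most $C\varrho$ in the blocks considered.

Except with probability $n^Ce^{\omega-c\omega^2}$, in no step does $X$, or a trajectory coming within $2\omega\sqrt s$ of $X(u)$, move more than $\omega\sqrt s/2$. By (N1), the probability that two particles are within $2\omega\sqrt s$ of $X$ at some grid time is at most $CRe^\omega(\varrho\omega^2s)^2\le n^Ce^{-\omega}$. This proves (R4) and the first two claims of (R1).

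For the cap, consider first the times within $se^{-3\omega}$ of a grid time. The expected total number of trajectories that meet $X$ at such times is at most $n^Ce^{-3\omega}$. By Markov's inequality we may assume that these meetings contribute at most $e^{-\omega}$ to each $q_u(y)$. We may also assume that all close trajectories are thick.

Given $\mathcal G$, the path of $X$ in a step is a bridge. At time $u+v$ in the remaining part of the step, its mass function is at most $C/\min(v,s-v)$. Its expected time on a given trajectory in that part is thus at most $C\omega$. After a meeting there, its transition probabilities over times up to $\sqrt{t_k}$ and distances up to $t_k^{0.4}$ are at least half the free ones. So the expected time on the trajectory after a meeting is at least $cn/\log n$. It follows that $q_u(y)\le C\omega\log n/n+e^{-\omega}<\omega^2/n$.

Finally, from any starting point, the expected number of steps of a block in which a given trajectory is close is at most $C\omega^2\sum_{l\le2e^\omega}l^{-1}\le C\omega^3$. By the Markov property, this number has an exponential tail on the scale $\omega^3$. The expected number of trajectories that are ever close is at most $n^C$. This proves (R2).

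**Step 2: (R3) and part (a).** We claim that, conditionally on $\mathcal F_j$, on $V_j$, and for $j+r<k\le j+5r$,
$$\|\Lambda_k(\xi^j)-\bar\Lambda_k\|_\omega\le\omega^Cn^{-1/2}.\tag{3.5}$$

Divide block $k$ into dyadic intervals $I$ of relative length $\delta$, where $1/n\le\delta\le1/8$. Let $\Lambda_I$ and $\bar\Lambda_I$ be the corresponding partial sums. Let $I^-$ be the time $|I|$ before the start of $I$, and let $\mathcal F(I^-)$ be the past at that time.

For $u\in I$, integrate out the motion of $X$ after $I^-$. The term of step $u$ becomes a linear statistic of $\xi^j_u$, with weight $\phi=p_{u-I^-}*h$ centered at $X(I^-)$. Here $\|\phi\|_1=\|h\|_1$ and $\|\phi\|_\infty\le C\|h\|_1/|I|$. On $V_j$ its mean is $\varrho(u)\|h\|_1$, up to a negligible relative error. By Bernstein's inequality, its fluctuation in $L^\omega$ is at most $C\omega(s/t_k)(\delta n)^{-1/2}$. Summing over $u$ and using Jensen's inequality,
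$$\big\|\mathbb E[\Lambda_I-\bar\Lambda_I\mid\mathcal F(I^-)]\big\|_\omega\le C\omega\sqrt{\delta/n}.$$

Let $\Theta_\delta$ be the sum of these conditional expectations over $I$. Grouped according to the intervals of relative length $\delta$, the difference $\Theta_{\delta/2}-\Theta_\delta$ is a sum of $1/\delta$ martingale differences. By Burkholder's inequality its norm is at most $C\omega^2n^{-1/2}$. The same bound holds for $\Theta_{1/8}$.

At the finest level, $\delta\asymp1/n$, we have $\|\Lambda_I\|_\omega\le\omega^C/n$. Indeed, consider a trajectory at distance $x$ from $X$ at the start of $I$. By Step 1, its number of close steps in $I$ has norm at most $C\omega^4\exp(-cx/(\omega\sqrt{|I|}))$. Sum this over the particles using (N1) and $\varrho|I|\le C$, and multiply by the cap.

The variables $\Lambda_I-\mathbb E[\Lambda_I\mid\mathcal F(I^-)]$ form two martingale difference sequences, one for even and one for odd $I$. Their sum has norm at most $\omega^Cn^{-1/2}$. Adding up the $O(\log n)$ levels proves (3.5).

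Take $j=i-r-1$. At time $t_i$, the system $\xi^j$ has at most $N(j,i)$ more particles than $\xi^i$. By (N2) and (3.2), given $\mathcal F_{j-1}$, this number exceeds $\omega$ with probability at most $e^{-\omega}$. By Step 1 each extra trajectory contributes at most $q$. So (3.5) and Markov's inequality give (R3) for $\xi^i$. Define
$$G_i=V_i\cap\Big\{\mathbb P\big[\text{(R1)–(R4) and }V_{i+2r}\text{ all hold}\ \big|\ \mathcal F_i\big]\ge1-e^{-\omega/4}\Big\}.$$
Part (a) follows from the above, Lemma 6 and Markov's inequality.

**Step 3: a product formula.** Assume (R1)–(R3), and fix a horizon $t_k$ with $i<k\le i+R+1$. An *edge* is the life of a particle of $\xi^i$ between consecutive mergers, cut at $t_i$ and $t_k$. Call an edge *hit* if $X$ meets it in a step in which it is close. By (R1), given $\mathcal G$, the edges are hit independently, with probabilities
$$q_e=1-\prod_{u\in e}(1-q_u)\le q .$$
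Let $S$ be the number of hit edges.

Under (R4), a hit edge causes one absorption if it is joined to time $t_i$ by a line of unhit edges, and none otherwise. Hence $N(i,k)=S-B$, where $B$ counts the hit edges of the second kind.

Starting from such an edge, add the nearest hit edge on each of its ancestral lines, and repeat for each added edge of the second kind. The result is a set of $w\ge3$ hit edges. It lies in a finite binary subtree and contains the root and all leaves of that subtree. Call any edge set of this shape a *screen*. There are at most $C^w$ screens of size $w$ with a given root, and the edges counted by $B$ are covered by disjoint, fully hit screens. So if edges are hit independently with probabilities at most $4q_e$,
$$\mathbb E[2^B;B\ge1]\le\exp\Big(\sum_{\text{screens}}\ \prod_{e\in\text{screen}}8q_e\Big)-1\le CRq^2 .\tag{3.6}$$

For $z\ge-\frac12$, apply (3.6) to the product measure tilted by $(1+z)^S$. Under this measure, a block contains more than $r$ hits with probability at most $C^r/r!$, so the truncation has no effect at our precision. For $z=-1$, note that $N(i,k)=0$ if and only if $S=0$. In all cases we may therefore replace $(1+z)^{\tilde N(i,k)}$, with relative error $O(n^{-3/2})$, by
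$$\prod_e(1+zq_e)=\exp\Big(z\sum_{i\le l<k}\Lambda_l-z\,\Pi_k-\frac{z^2}2\Sigma_k+O(Rq^2)\Big).\tag{3.7}$$
Here
$$\Pi_k=\sum_e\sum_{u<u'\in e}q_uq_{u'},\qquad\Sigma_k=\sum_e\Big(\sum_{u\in e}q_u\Big)^2,$$
and both are $O(Rq)$. On $G_i$, the failure of (R1)–(R4) contributes at most $4^{r(R+1)}e^{-\omega/4}$. This is negligible relative to (3.7), which is at least $e^{-CR}$.

**Step 4: part (b).** Put $\ell=i+R$, $Y_l=\Lambda_l-\bar\Lambda_l$, $\Delta\Pi=\Pi_{\ell+1}-\Pi_\ell$ and $\Delta\Sigma=\Sigma_{\ell+1}-\Sigma_\ell$. We take expectations given $\mathcal F_i$ and (R1)–(R3). The random part of the exponent in (3.7) is $O(Rn^{-0.49})$. Expanding to second order, the logarithm in (b) equals
$$z\big(\bar\Lambda_\ell+\mathbb EY_\ell-\mathbb E\Delta\Pi\big)+z^2\Big(\tfrac12\operatorname{Var}Y_\ell+\sum_{i\le l<\ell}\operatorname{Cov}(Y_l,Y_\ell)-\tfrac12\mathbb E\Delta\Sigma\Big)+O(n^{-1.4}).$$
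On $V_i$, the density estimate and (3.5) show that $\mathbb EY_\ell$ is negligible. Apart from $\bar\Lambda_\ell$, all the other terms in the brackets are $O(n^{-0.9})$. It remains to show that they do not depend on $\mathcal F_i$, up to negligible errors.

Suppose that $l\ge i$ and $l+r\le k\le\ell$. On $V_i$, the densities of $\xi^i\subset\bar\xi^{\,l}$ at time $t_k$ differ by a negligible fraction. So, except with negligible probability, the two systems agree within distance $n\sqrt{t_k}$ of $X$ at that time. They then agree within distance $\frac n2\sqrt{t_k}$ throughout block $k$. We use this three times.

- If $l<\ell-r$, then $Y_\ell$ can be computed from $\bar\xi^{\,l+1}$. This version is independent of $\mathcal F_{l+1}$, so $\operatorname{Cov}(Y_l,Y_\ell)$ is negligible.
- The variables $Y_l$ with $l\ge\ell-r$ can be computed from $\bar\xi^{\,i}$.
- By $V_{i+2r}$, no edge near $X$ at time $t_\ell$ was born before $t_{\ell-r}$, except with negligible probability. So $\Delta\Pi$ and $\Delta\Sigma$ can be computed from $\bar\xi^{\,i}$ and the steps after $t_{\ell-r}$.

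Clip the new versions to the bounds that the old ones satisfy. By translation invariance, the law of $\bar\xi^{\,i}$ seen from $X$ does not depend on $\mathcal F_i$. This proves (b), with $a_i=\bar\Lambda_{i+R}+O(n^{-0.9})$.

**Step 5: Theorem 2.** Multiply the two expectations in (b) by $(1+z)^{N(t_i)}$ and integrate. We use (3.3) to insert and remove the truncation. By (a), the event $G_i^c$ contributes at most $e^{CrR-\omega/5}u_{i-r-2}(z)$, plus a negligible relative error. Moreover $u_{i-r-2}(z)\le e^{CR}u_{i+R}(z)$, by monotonicity if $z\ge0$ and by (3.1) otherwise. Hence
$$\log\frac{u_{i+R+1}(z)}{u_{i+R}(z)}=a_iz+b_iz^2+O(n^{-1.4}).\tag{3.8}$$

Every polynomial $\psi(z)=az+bz^2$ satisfies
$$\psi(z)=-4z(z+1)\,\psi(-\tfrac12)+z(2z+1)\,\psi(-1).$$
So the logarithm of $u_i(z)\,u_i(-\tfrac12)^{4z(z+1)}\,u_i(-1)^{-z(2z+1)}$ has increments $O(i^{-1.4})$, and it converges uniformly in $z$. By (3.1), $u_i(-\frac12)=e^{-i}$ and $u_i(-1)\sim\pi e^{-2i}/i$. This proves Theorem 2.

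Taking $z=-\frac12$ in (3.8) gives $a_i=2+O(n^{-0.9})$. Thus $\bar\Lambda_k=2+O(n^{-0.9})$ for $n/2\le k\le3n$.

**Step 6: part (c).** Take the horizon $t_{i+1}$ in Step 3. Then $S$ is a sum of independent Bernoulli variables with means at most $q$ and total mean $2+O(n^{-0.49})$. This gives (c) for $S$. Summing over screens as in (3.6), for $l\le r$,
$$\mathbb P[S\ge l,B\ge1\mid\mathcal G]\le\sum_{w\ge3}(Cr)^wq^{w-1}\,\frac{2^l}{l!}.$$
So (c) holds for $N_i=S-B$ as well. ∎

### 3.4. The tilted lineage

From now on $z=\lambda-1$ and $u_k=u_k(\lambda-1)$. Let $Q_k$ have density $\lambda^{N(t_k)}/u_k$ with respect to $\mathbb P$. The *value* of the tagged leaf at time $t$ is $g(0)+N(t)$, and we put
$$y_k=g(0)+N(t_k)-\alpha k .$$
Theorem 2 and the relation $\alpha\log\lambda=2z+1$ give
$$e^nu_n\,n^{-3/2}\sim C\lambda^{m(t_n)} .\tag{3.9}$$
Applied with a slightly larger $z$, the theorem gives
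$$Q_n[y_n>x]\le n^C\exp\big(-cx\min(1,x/n)\big),\qquad x\ge0.\tag{3.10}$$
This bound allows us to sum negligible errors over the possible values of $y_n$.

**Lemma 7.** *Let $n\le n'\le2n$ and $T=n'-n$.*

*(i) There is a probability $\tilde Q$, equal to $Q_n$ on $\mathcal F_n$, such that $Q_{n'}[B]=(1+O(n^{-1/4}))\tilde Q[B]$ up to a negligible error, uniformly in $B\in\mathcal F_{n'}$. Under $\tilde Q$ one can construct a Brownian motion $b$ of variance $\alpha$, independent of $\mathcal F_n$, such that except with negligible probability*
$$\big|N(n,k)-\alpha(k-n)-b_v\big|\le T^{1/4}\log^Cn\qquad(n\le k\le n',\ |k-n-v|\le1).$$

*(ii) Suppose $T$ is at most a fixed power of $\log n$. For events determined by $\mathcal F_n$ and $N_n,\dots,N_{n'-1}$, the first claim also holds for the law under which these counts are i.i.d. Poisson$(\alpha)$ and independent of $\mathcal F_n$.*

*Proof.* (ii) Iterate Lemma 3(c). By (3.3) we may discard counts larger than $r$. Then all weights collected after time $t_{n-r-2}$ are at most $\exp(\log^Cn)$. So by Lemma 3(a) we may also discard the events $G_i^c$. Finally, tilting Poisson$(2)$ by $\lambda^l$ gives Poisson$(\alpha)$.

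(i) Put $R'=R+r+2$. For $0\le\theta\le\log4$ define
$$\Xi_k(\theta)=\mathbb E[e^{\theta\tilde N(k,k+R')}\mid\mathcal F_k],\qquad e^{\Psi_k(\theta)}\,\Xi_k(\theta)=\mathbb E[e^{\theta(N_k\wedge r)}\,\Xi_{k+1}(\theta)\mid\mathcal F_k].$$
Apply Lemma 3(a),(b) at index $k+r+2$, together with (3.8). Outside an exceptional event,
$$\Psi_k(\theta)=\log\frac{u_{k+R'+1}(e^\theta-1)}{u_{k+R'}(e^\theta-1)}+O(n^{-1.4})=2(e^\theta-1)+O(n^{-0.9}).\tag{3.11}$$
When the argument is omitted, $\theta=\log\lambda$. Let $\tilde Q$ be the extension of $Q_n$ whose conditional density in block $k$ is $\lambda^{N_k\wedge r}\Xi_{k+1}/(e^{\Psi_k}\Xi_k)$. Exceptional events are negligible under $\tilde Q$, by the moment bound used for (3.3).

Let $E$ be the event that (3.11) holds throughout and that $N_k\le r$ for $n-R'\le k<n'$. Its complement is negligible under $Q_{n'}$. On $E$ the densities telescope:
$$\frac{d\tilde Q}{dQ_{n'}}=(1+O(n^{-0.4}))\,\frac{\Xi_{n'}}{\Xi_n}.\tag{3.12}$$

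Let $G_k'$ be the event that $\mathbb P[G_k\cap\dots\cap G_{k+R'}\mid\mathcal F_k]\ge1-e^{-\omega/10}$. On $G'_k$, iterating Lemma 3(c) gives $\Xi_k=e^{2zR'}(1+O(n^{-1/4}))$. By Lemma 3(a), $G_k'$ fails with conditional probability at most $e^{-\omega/11}$ given $\mathcal F_{k-r-2}$, outside an exceptional event.

Now $1\le\Xi_k\le4^{rR'}$. So, once the counts just before $t_n$ are at most $r$, the density of $\tilde Q$ over $r+2$ blocks is at most $e^{CrR'}$. It follows that, apart from the events discarded above, the $\tilde Q$-probability that some $G_k'$ fails is at most $e^{-\omega/12}$. By (3.12) this failure is negligible under $Q_{n'}$ too. On $G_k'\cap G_{k+1}'$ the one-block density is at most $C\lambda^r$, so Lemma 3(c) shows that $E^c$ is negligible under $\tilde Q$. Now (3.12) gives the first claim.

For the second claim, let $f_k(\theta)=\theta\tilde N(n,k)+\log\Xi_k(\theta)$. Then $\mathbb E[e^{f_{k+1}}\mid\mathcal F_k]=e^{f_k+\Psi_k}$. Differentiating twice at $\theta=\log\lambda$ gives
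$$\tilde Q[f'_{k+1}-f'_k\mid\mathcal F_k]=\Psi_k',\qquad\operatorname{Var}_{\tilde Q}(f'_{k+1}\mid\mathcal F_k)+\tilde Q[f''_{k+1}-f''_k\mid\mathcal F_k]=\Psi_k''.$$
The $l$-th derivative of $\Psi_k$ is $O((rR')^l)$. By the Landau–Kolmogorov interpolation inequality and (3.11), both $\Psi_k'$ and $\Psi_k''$ equal $\alpha+O(n^{-0.8})$. Also $|f_k'-\tilde N(n,k)|\le rR'$ and $|f''_k|\le(rR')^2$.

Thus $N(n,k)-\alpha(k-n)$ is within $T^{1/5}\log^Cn$ of a martingale whose increments are at most $\log^Cn$. By Azuma's inequality, its predictable quadratic variation is $\alpha(k-n)+O(\sqrt T\log^Cn)$. In its Skorokhod embedding, the time increments have exponential tails on the scale $\log^Cn$. So the embedding times satisfy the same estimate, except with negligible probability. The modulus of continuity of $b$ completes the proof. ∎

Let $\gamma_S$ be the centered Gaussian density of variance $\alpha S$. For $y>0$ put
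$$K_S(x,y)=\gamma_S(x-y)\big(1-e^{-2xy/(\alpha S)}\big)_+ .$$
This is the transition density of $b$ killed at $0$.

**Lemma 8.** *Let $n^{0.9}\le j\le n^{0.95}$ and $|\beta|\le2L$. Let $y\in\mathbb Z-\alpha n$ with $y\ge\beta+L$, and let $F\in[0,1]$ be $\mathcal F_j$-measurable. Up to negligible errors,*
$$Q_n\big[F;\ y_k\ge\beta\text{ for }j\le k\le n,\ y_n=y\big]$$
*lies between the two numbers $(1\pm L^{-1/7})\,Q_j\big[F\,K_{n-j}(y_j\pm n^{0.4},\,y-\beta)\big]$.*

*Proof.* We go backward in time. In the last $L$ blocks, use Lemma 7(ii) and the local limit theorem. A path ending at $y$ touches the barrier in these blocks only with negligible probability. So they produce the factor $K_L(y_{n-L}-\beta,y-\beta)$, with relative error $O(L^{-1/3})$.

Cut $[j,n-L]$ into $O(\log n)$ intervals $[k,k']$ with $k'\le2k$ and $k'-k\le S:=n-k'$. If $A_0$ is large, Lemma 7(i) couples the path on such an interval to a Brownian motion within $\Delta=S^{1/3}$.

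The second factor of $K_S$ increases in $x$. So for $x\le x'\le x+2\Delta$, up to a negligible error,
$$K_S(x,\cdot)\le(1+C\Delta S^{-1/2}\log n)\,K_S(x',\cdot).$$
Suppose that the later blocks have produced the upper bound $K_S(y_{k'}-\beta+\delta,\cdot)$, with $\delta\ge0$. If the path stays above $\beta$, the Brownian motion stays above $\beta-\Delta$. The last inequality and the semigroup property then give the upper bound $K_{n-k}(y_k-\beta+\delta+\Delta,\cdot)$. The lower bound is obtained in the same way, with $-\delta$ and $-\Delta$.

The shifts add up to less than $n^{0.4}$, and the same inequality lets us enlarge them to this value. The relative errors add up to less than $L^{-1/7}$. ∎

### 3.5. Proof of Proposition 4

At each merger, declare the higher of the two particles the winner, breaking ties with a coin. Each particle has exactly one leaf that has always been on the winning side. We call it the *champion*. Its value is the height of the particle. Put
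$$w_n(y)=Q_n\big[\lambda^{g(0)};\ \text{the tagged leaf is champion at }t_n,\ y_n=y\big].$$
By translation invariance,
$$v_n(k)=e^nu_n\sum_{l\ge k}\lambda^{-l}\,w_n(l-\alpha n).\tag{3.13}$$

We first compare being champion with staying above a barrier. Let $n^{0.9}\le k\le n$. Champions have density $e^{-k}$, so
$$Q_k[\lambda^{g(0)};\text{champion at }t_k,\ y_k<-L]\le\lambda^{\alpha k-L}e^{-k}/u_k\le n^C\lambda^{-L}.$$
This is negligible.

Conversely, a lineage with $y_k\ge L$ can lose in block $k$ only to a particle of height at least $h=\alpha k+L$. Up to time $t_{k+2}$, such particles have density at most $\lambda^{-h}u_{k+2}\le n^C\lambda^{-L}/t_k$. By (3.2) and (N2), absorbing one in block $k$ has negligible $Q_{k+1}$-probability. Lemma 7(i), applied along dyadic times, transfers both estimates to $Q_n$.

Let $n^{0.9}\le j\le n^{0.95}$ and $\epsilon_n=C/\log n$. Up to negligible errors, $w_n$ has no mass below $-L$, and Lemma 8 gives
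$$w_n(y)\le(1+\epsilon_n)\sum_xw_j(x)K_{n-j}(x+n^{0.4},y+2L)\qquad(y\ge-L),\tag{3.14}$$
$$w_n(y)\ge(1-\epsilon_n)\sum_xw_j(x)K_{n-j}(x-n^{0.4},y-L)\qquad(y\ge2L).\tag{3.15}$$

Set $M_n^\pm=\sum_yw_n(y)(y\pm n^{0.45})_+$. For $x>0$ we have
$$\sum_yy\,K_S(x,y)=x\,(1+O(S^{-1/2})),\qquad\sum_yK_S(x,y)\le Cx/\sqrt S .$$
Since $j^{0.45}\ge n^{0.4}$, it follows, up to negligible errors, that
$$M_n^+\le(1+C\epsilon_n)M_j^+,\qquad M_n^-\ge(1-C\epsilon_n)M_j^-,\qquad\sum_yw_n(y)\le Cn^{-1/2}M_j^+ .\tag{3.16}$$
Any large $n$ can be reached from a given large $j$ by steps of this kind, and the errors along the way add up to $O(1/\log j)$. So $M_n^+$ is bounded, and $M_n^+-M_n^-=O(n^{-0.05})$. Both sequences therefore converge to the same limit $\kappa_\nu$, uniformly in $\nu$.

We show that $\kappa_{\delta_0}>0$. By Theorem 2, $y_j/\sqrt j$ is asymptotically normal under $Q_j$. Fix a large $j_0$ and then a large $K$. Define $\tilde w_n$ like $w_n$, but replace "champion" by two conditions: the tagged particle has at most $K$ leaves at time $t_{j_0}$, and at each later merger the tagged value exceeds the partner's height. Then $\tilde M_{j_0}^-\ge1$.

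The proof of (3.15) applies to $\tilde w$, so $\liminf\tilde M_n^-\ge\frac12$. Each leaf counted by $\tilde w_n$ shares its particle at time $t_{j_0}$ with a leaf that is champion at $t_n$ and has at least the same value. Hence $M_n^-\ge\tilde M^-_n/K$, and $\kappa_{\delta_0}>0$.

Finally take $j=\lceil n^{0.9}\rceil$. By (3.10) only $x\le n^{0.49}$ matters in (3.14) and (3.15). For such $x>0$ and $y\le2n^{1/4}$,
$$K_{n-j}(x,y)\sim\sqrt{2/\pi}\,\alpha^{-3/2}\,xy\,n^{-3/2},$$
and always $K_{n-j}(x,y)\le Cxy\,n^{-3/2}$. Therefore
$$w_n(y)=\big(\sqrt{2/\pi}\,\alpha^{-3/2}\kappa_\nu+o(1)\big)\,y\,n^{-3/2}\qquad(L^2/2\le y\le n^{1/4}),$$
and $w_n(y)\le C(y+3L)n^{-3/2}$ for all $y\ge-L$. Insert this in (3.13), and use (3.9) and $m(t_n)-\alpha n=O(\log n)$. ∎

### 3.6. Proof of Theorem 1

Let $\mathsf Y_s$ be the flow of the equation $\dot v(k)=2v(k-1)-v(k-1)^2-v(k)$. In terms of the Yule tree of age $s$,
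$$\mathsf Y_sv(k)=1-\mathbb E\prod_u\big(1-v(k-d_u)\big).$$
Its linearization is $\mathsf L_sv(k)=\mathbb E\sum_uv(k-d_u)$. This is $e^s$ times the convolution of $v$ with Poisson$(2s)$. For sequences with values in $[0,1]$ we have $|\mathsf Y_sv-\mathsf Y_sv'|\le\mathsf L_s|v-v'|$.

**Step 1: an absolute error bound.** Let $t$ lie in block $n$, and write $v(k)=\mathbb P_t[H\ge k]$. Let $P_{k,l}$ be the probability that two given neighboring sites hold particles of heights at least $k$ and $l$. The index $*$ means no condition on the height, and $v(*)=1$. Then
$$\varrho'=-P_{*,*},\qquad\big(\varrho\,v(k)\big)'=2P_{k-1,*}-P_{k-1,k-1}-2P_{k,*}.\tag{3.17}$$

Go back by the time $s=t/\sqrt n$. Let $\chi_s(x)$ be the probability that two walks from neighboring sites do not meet up to time $s$ and end at relative position $x$. Its total mass is $\bar\chi_s\asymp1/n$, and $\chi_s(x)\le C\bar\chi_s/s$.

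Let $P'_{k,l}(x)$ be the analogue of $P_{k,l}$ at time $t-s$, for the sites $0$ and $x$. By reversibility of the walk, $\sum_x\chi_s(x)P'_{k,l}(x)$ is the expected number of pairs of particles, with the required heights, that avoid each other and end at the two given sites. It differs from $P_{k,l}$ only when a third particle meets one of the two. By (N1) and (3.2), the difference is at most
$$C\bar\chi_s\varrho^2\cdot\varrho s\log n/n\le C\bar\chi_s\varrho^2\,n^{-1/2}\log n .$$

Next, consider at time $t-s$ the stationary field obtained by adding the two indicators that define $P'_{k,l}$. By (N1), all its off-diagonal covariances are nonpositive. Since sums over large boxes have nonnegative variance, these covariances have total absolute value at most $C\varrho$. So replacing $P'_{k,l}(x)$ by the product of its marginals costs at most $C\bar\chi_s\varrho/s\le C\bar\chi_s\varrho^2n^{-1/2}$. The marginals change by $O(\varrho s/t)$ between $t-s$ and $t$. Altogether,
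$$P_{k,l}=\bar\chi_s\varrho^2\big(v(k)v(l)+O(n^{-1/3})\big).$$
In the clock $\log(1/\varrho)$, (3.17) is thus the Yule equation with error $O(n^{-1/3})$. By Gronwall's inequality, if $\varrho(t)=e^{-n-\sigma}$ with $0\le\sigma\le1$,
$$\sup_k\big|\mathbb P_t[H\ge k]-\mathsf Y_\sigma v_n(k)\big|\le Cn^{-1/3}.\tag{3.18}$$

**Step 2: a weighted error bound.** We claim that, with $y=k-m(t_n)$,
$$|v_{n+1}(k)-\mathsf Y_1v_n(k)|\le n^{-c}(1+y_+)\lambda^{-y}.\tag{3.19}$$
For $y\le\frac1{10}\log n$ this follows from (3.18). For larger $y$ we compare both terms with $\mathsf L_1v_n(k)$. For $\mathsf Y_1v_n(k)$, Bonferroni's inequality and Proposition 4 bound the difference by $C(y+L)^2\lambda^{-2y}$.

For $v_{n+1}(k)$, count the leaves that are champions at $t_n$ and have value at least $k$ at $t_{n+1}$. By Lemma 7(ii), their density is
$$e^{-n-1}\Big((1+O(n^{-1/4}))\,\mathsf L_1v_n(k)+\lambda^{-y}\cdot\text{negligible}\Big).$$
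To obtain $e^{-n-1}v_{n+1}(k)$ we must remove those that lose during block $n$. Put $M=\frac1{40}\log n$. By Lemma 7(ii), the leaves with $N_n>M$ contribute an error smaller than (3.19) allows.

Any other leaf to be removed had value at least $k-M$ at time $t_n$, and then met a particle of height at least $k-M$. These two events occur disjointly. By Proposition 4 and the count just made, particles of that height have density at most $Ce^{-n}(y+L)\lambda^{M-y}$ up to time $t_{n+2}$. By Reimer's inequality and (3.2), these leaves contribute at most $C(y+L)^2\lambda^{2M-2y}\log n$, plus a negligible multiple of $\lambda^{-y}$. This proves (3.19).

**Step 3: the limit law.** Let $\varrho(t)=e^{-n-\sigma}$ with $0\le\sigma<1$. Let $y=k-m(t)$ stay bounded, and put $T=L^5$. Propagate the errors (3.19) from the last $T$ blocks with $\mathsf L$. Since $e^s\,\mathbb E\lambda^{\mathrm{Poisson}(2s)}=\lambda^{\alpha s}$, their total effect is $O(T^2n^{-c})$. Together with (3.18), this gives
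$$\mathbb P_t[H<k]=\mathbb E\prod_u\big(1-v_{n-T}(k-d_u)\big)+o(1),$$
where the product runs over a Yule tree of age $s=T+\sigma$.

We have $k-d_u-m(t_{n-T})=y+\alpha s-d_u+o(1)\le CT$. Since $W_s\to0$, all the numbers $\alpha s-d_u$ are large. By Proposition 4, the leaves with $\alpha s-d_u\le2L^2$ contribute at most $CL^2W_s$ to $\sum_uv_{n-T}(k-d_u)$, and the same bound holds for their contribution to $Z_s$. This tends to $0$ in probability, because $\sqrt s\,W_s$ is tight. The other terms are uniformly small, and their sum is $C_\nu\lambda^{-y}Z_s+o(1)$ in probability. Hence
$$\mathbb P_t[H<k]=\mathbb E\exp\big(-C_\nu Z\lambda^{m(t)-k}\big)+o(1).\tag{3.20}$$
Take $\nu=\delta_0$ and $C_*=C_{\delta_0}$. By monotonicity in $k$ and positivity of $Z$, the convergence is uniform in $k$. This is the first assertion.

**Step 4: the decorations.** Let $f:\mathbb Z\to[0,\infty]$ be nondecreasing and zero on the negative integers. Choose the marks so that $\mathbb P[g\ge-h]=1-e^{-f(h)}$, and write $C_f$ for $C_\nu$. Then the left side of (3.20) is the Laplace functional $\mathbb E_t\exp(-\sum_xf(d(x)-k))$.

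Choose $k_n$ with $k_n-m(t_n)\sim n^{1/6}$. Let $\zeta_n$ be the restriction of $\sum_x\delta_{d(x)-k_n}$ to $[0,\infty)$, under $\mathbb P_{t_n}$ conditioned on $\max_xd(x)\ge k_n$. By Proposition 4,
$$\mathbb E\big[1-e^{-\langle f,\zeta_n\rangle}\big]\longrightarrow C_f/C_*\qquad\text{uniformly in }f.$$
Apply this to $f=\delta+\infty\cdot\mathbf 1_{[1/\delta,\infty)}$ on $[0,\infty)$ and let $\delta\downarrow0$. The uniformity shows that the $\zeta_n$ are tight on the countable set of finite, nonzero configurations. Nondecreasing test functions determine laws on this set. So $\zeta_n$ converges in law to some $\zeta$, and
$$C_f=C_*\,\mathbb E[1-e^{-\langle f,\zeta\rangle}].$$

Lowering all marks by one gives $C_{f(\cdot-1)}=C_f/\lambda$. Thus $\mathbb P[\max\zeta\ge1]=1/\lambda$. On that event, shifting $\zeta$ down by one and deleting its negative points reproduces the law of $\zeta$. It follows that $\max\zeta$ is geometric. It also follows that the laws of $(\zeta\{h\},\zeta\{h-1\},\dots,\zeta\{0\})$ given $\max\zeta=h$ are consistent in $h$. They define the sequence $D$.

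With this choice, $\mathbb E\exp(-C_fZ\lambda^{-a})$ is the Laplace functional of the process in Theorem 1. Since $k$ may be shifted by any fixed integer, (3.20) proves the second assertion. ∎

## 4. Open problems

### 4.1. Other dimensions

The identities (3.1) hold on $\mathbb Z^d$ in their exact form. Quadratic interpolation between them suggests the formula
$$\mathbb E(1+z)^{N(t)}\asymp\varrho(t)^{-2z}\,\big(t\varrho(t)\big)^{-z(2z+1)}\qquad(d\ge2).$$
For $d\ge3$ the product $t\varrho(t)$ converges. We therefore expect Theorem 1 to hold there with Bramson's coefficient $3/2$. We have not proved this, since property (R1) is specific to the plane. For $d=1$ the deviation from mean-field behavior is of order one at every scale. We expect even the leading constant to change, and we do not know its value.

### 4.2. The torus

On a planar torus with $V$ sites, all walks eventually merge into one tree. It is natural to conjecture that its height is
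$$\alpha\log V-\frac{3+(\alpha-1)(\alpha-2)}{2\log\lambda}\log\log V+O(1),$$
with the same decorations as in Theorem 1. The random shift should then be the one of Kingman's coalescent.

### 4.3. The decorations

Our proof does not identify $C_*$ or the law of $D$. Both are produced at bounded times, where the interaction is strong, so we expect them to depend on the lattice. A description of $D$ in terms of the environment of the tilted lineage would be the analogue of the cluster descriptions in [1, 4].
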